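\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Kbar}{\overline K}
\newcommand{\kbar}{\overline k}
\newcommand{\hh}{\widehat h}
\newcommand{\di}{d_{\mathrm i}}
\newcommand{\ds}{d_{\mathrm s}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Uniform Bounds for Integral Points in Orbits in Characteristic $p$}
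\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the characteristic $p$ form of Silverman's uniformity conjecture for integral points in orbits. Let $\varphi$ be a non-isotrivial rational function of degree $d\ge2$ over a global function field of genus $g$, minimal outside a finite set of places $S$. Then an orbit of $\varphi$ contains at most $\log_d(1+\deg S)+C(d,g)$ points that are $S$-integral relative to a given non-exceptional point. The dependence on $S$ is optimal, and the constant is independent of the map, the two points, the constant field, and $p$. We also obtain the bound $4\#S+C(d,g)$ and a uniform theorem on primitive divisors. The proofs combine a determinantal extension of the $abc$ inequality with bounds for the inseparability of cross ratios of iterated preimages.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

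Silverman \cite{SilInt} showed that an orbit of a rational function $\varphi\in\bQ(z)$ of degree at least $2$ meets $\bZ$ in a finite set unless $\varphi^2$ is a polynomial. Carney, Hindes, and Tucker found the counterpart in characteristic $p$.

\begin{thm}[{\cite[Theorem 1.4]{CHT}}]\label{old}
Let $K$ be a finite extension of $\Fp(t)$, let $S$ be a finite set of places, and let $\varphi\in K(z)$ be non-isotrivial of degree at least $2$. If $\alpha,\beta\in K$ and $\beta$ is not exceptional, then only finitely many points of $O^+_\varphi(\alpha)=\{\varphi^n(\alpha):n\ge1\}$ are $S$-integral relative to $\beta$.
\end{thm}

Here $\varphi$ is \emph{isotrivial} if it is conjugate over $\Kbar$ to a function with constant coefficients, and $\beta$ is \emph{exceptional} if $\varphi^{-2}(\beta)=\{\beta\}$. For $x,y\in\bP^1(K)$ and a place $v$, choose homogeneous coordinates of minimal valuation $0$ and put $\lambda_v(x,y)=v(x_0y_1-x_1y_0)$. Then $x$ is \emph{$S$-integral relative to} $y$ if $\lambda_v(x,y)=0$ for all $v\notin S$.

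The number of integral points cannot be bounded in terms of the degree alone, since conjugating by $z\mapsto cz$ clears the denominators of as many iterates as one likes. Silverman conjectured that over $\bQ$ this is the only obstruction: for maps with minimal resultant, the number of integers in an infinite orbit should be bounded in terms of the degree \cite[Conjecture 3.47]{SilBook}.

\begin{defn}
Let $r_v(\varphi)$ be the valuation of the resultant of a homogeneous lift of $\varphi$ whose coefficients have minimal valuation $0$. We call $\varphi$ {\bf minimal} at $v$ if $r_v(\varphi)\le r_v(\sigma\varphi\sigma^{-1})$ for all $\sigma\in\PGL_2(K)$.
\end{defn}

A map is minimal wherever it has good reduction. Over a principal ideal domain every map has a conjugate that is minimal at all primes; see \cite{BM}, where this notion is also compared with Silverman's. We prove the conjecture over rational function fields.

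\begin{thm}\label{simple}
For each $d\ge2$ there is a constant $C(d)$ with the following property. Let $k$ be a finite field, and let $\varphi\in k(t)(z)$ be non-isotrivial of degree $d$ and minimal at every prime of $k[t]$. If $\varphi^2$ is not a polynomial, then each orbit of $\varphi$ in $\bP^1(k(t))$ contains at most $C(d)$ elements of $k[t]$.
\end{thm}

This is the case $S=\{\infty\}$, $\beta=\infty$ of our main theorem. We write $\deg S$ for the sum of the degrees of the places in $S$ over the constant field.

\begin{thm}\label{main}
For all $d\ge2$ and $g\ge0$ there is a constant $C=C(d,g)$ with the following property. Let $K$ be a finite extension of $\Fp(t)$ of genus $g$, let $S$ be a finite set of places, and let $\varphi\in K(z)$ be non-isotrivial of degree $d$ and minimal at all places outside $S$. Let $\alpha,\beta\in\bP^1(K)$, with $\beta$ not exceptional. Then the number of points of $O^+_\varphi(\alpha)$ that are $S$-integral relative to $\beta$ is at most
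\[ \log_d(1+\deg S)+C. \]
\end{thm}

Every map is minimal outside some finite set, so this contains Theorem \ref{old}. The places of bad reduction need not lie in $S$, and no height enters the bound. The term $\log_d(1+\deg S)$ is attained, up to a constant, along every infinite orbit (Example \ref{ex1}).

The degrees of the places can also be removed from the bound. Call $\varphi$ {\bf additive} if it is conjugate over $\Kbar$ to a polynomial $\sum c_iz^{p^i}$.

\begin{thm}\label{card}
Under the hypotheses of Theorem \ref{main}, the number of $S$-integral points is at most $4\#S+C(d,g)$. If $\varphi$ is separable and not additive, it is at most $\#S+C(d,g)\log(\#S+2)$.
\end{thm}

The number can be as large as $\#S-1$ (Example \ref{ex2}). We have not been able to decide whether $\#S+C(d,g)$ is always a bound.

Our last theorem is a uniform version, for rational functions, of the primitive divisor theorem for polynomials in \cite[Theorem 1.6]{CHT}. We write $\hh$ for the canonical height of $\varphi$.

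\begin{thm}\label{zsig}
In the setting of Theorem \ref{main}, suppose that $\varphi$ is not additive, $\alpha$ is not preperiodic, and $\beta\notin O^+_\varphi(\alpha)$. If
\[ n\ge C(d,g)+\log_d(1+\deg S)+2\log_2\bigl(1+\hh(\beta)/\hh(\alpha)\bigr), \]
then there is a place $v\notin S$ with $\lambda_v(\varphi^n(\alpha),\beta)>0$ and $\lambda_v(\varphi^i(\alpha),\beta)=0$ for $1\le i<n$.
\end{thm}

This fails for additive maps (Example \ref{ex4}), and Theorem \ref{main} fails for isotrivial maps (Example \ref{ex3}).

Over number fields, Hsia and Silverman \cite{HsS} bounded the number of integral points by a quantity that is exponential in $\#S$ and involves the ratio of the heights of $\varphi$ and $\beta$ to $\hh(\alpha)$. See Yap \cite{Yap} for later bounds, and Mello \cite{Mello} for function fields of characteristic $0$. In characteristic $p$, Hindes \cite{Hindes} strengthened Theorem \ref{old} to an asymptotic comparison of numerators and denominators, for a fixed map and targets that are not post-critical.

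The proof of Theorem \ref{old} uses equidistribution to find a non-constant cross ratio in some $\varphi^{-n}(\beta)$, and then applies results of Voloch \cite{Voloch} and Wang \cite{Wang}. We also work with these cross ratios, but uniformity requires two further ingredients.

The first is a lower bound for $\hh(\alpha)$ in terms of the height of $\varphi$, of the kind predicted by the dynamical Lang conjecture \cite[Conjecture 4.98]{SilBook}. We prove the form we need as Theorem \ref{lang}. Its division of the bad places into two types goes back to Hindry and Silverman \cite{HS}, and its energy estimate to Baker \cite{Baker06} and Favre and Rivera-Letelier \cite{FRL}. For related uniformity results over function fields, see \cite{DP,JX,Looper} in dynamics and \cite{GG,LY} for abelian varieties. Our diophantine input is a determinant of the type introduced by L\"owner \cite{Low}, evaluated at randomly chosen points of the orbit. It degenerates only along Riccati equations, which are treated by Frobenius descent as in \cite{Osgood,Voloch}; see also \cite{HJ}.

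The second ingredient is control of inseparability. For a $q$-th power, the $abc$ inequality has an error of $q$ times the genus. Here $q$ is unbounded, and so is the genus of the field generated by the preimages of $\beta$. We show that their product is negligible for every sufficiently high iterate unless $\varphi$ is additive. For additive maps this is false, but a comparison of two iterates shows that it fails only a bounded number of times.

Section \ref{prelim} fixes notation, and Section \ref{heights} proves the height bound. Section \ref{inverse} studies inseparability of inverse images, and Section \ref{counting} deduces lower bounds for truncated counting functions. Theorem \ref{main} is proved in Section \ref{proofmain}, and Theorems \ref{card} and \ref{zsig} in Section \ref{proofcard}. Section \ref{examples} contains the examples.

\section{Preliminaries}\label{prelim}

From now on the global field in the theorems is called $K_0$, its constant field is $k$, and $K=K_0\kbar$. The places of $S$ lie below exactly $\deg S$ places of $K$. The map $\varphi\in K(z)$ is non-isotrivial of degree $d=\ds\di$, where $\ds$ and $\di$ are its separable and inseparable degrees. We write $\varphi^\sigma=\sigma\varphi\sigma^{-1}$.

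The letters $C,c$ denote positive constants depending only on $d$ and $g$, which may change from line to line. The same convention governs $O(\cdot)$, $\ll$, $\asymp$, and the word ``bounded''.

\subsection{Places, heights, and reduction}
Valuations $v$ of $K$ have value group $\bZ$, and $w$ denotes an extension of $v$ to a finite extension $L$. Sums over $w$ carry the weights $e(w/v)/[L:K]$, so they do not depend on $L$. The \emph{measure} of a set of places is the sum of its weights. Put $w^+=\max(w,0)$. The height of a point of projective space is $h(x)=-\sum_w\min_iw(x_i)$, and the height of a map is that of its coefficient vector. For $x\ne y$,
\begin{equation}\label{basic}
\sum_w\lambda_w(x,y)=h(x)+h(y),\qquad \lambda_w(x,y)\ge\min(\lambda_w(x,z),\lambda_w(z,y)).
\end{equation}
We have $\sum_wr_w(\varphi)=2dh(\varphi)$ and $|\hh-h|\ll h(\varphi)$. If $F=(F_0,F_1)$ and $X$ are lifts of $\varphi$ and $x$ of minimal valuation $0$, put $f_w(x)=\min_iw(F_i(X))$. Then $0\le f_w\le r_w(\varphi)$. It follows that, for $\sigma\in\PGL_2(\Kbar)$,
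\begin{equation}\label{lip}
\lambda_w(\varphi(x),\varphi(y))\ge\lambda_w(x,y)-2r_w(\varphi),\qquad
|\lambda_w(\sigma x,\sigma y)-\lambda_w(x,y)|\le r_w(\sigma).
\end{equation}

\begin{lem}\label{interp}
If a map $\psi$ of degree $d$ sends $2d+1$ distinct points $a_i$ to points $b_i$, then it is defined over the field generated by the $a_i$ and $b_i$, and $h(\psi)\le\sum_i(dh(a_i)+h(b_i))$.
\end{lem}
\begin{proof}
The conditions are linear in a pair $(A_0,A_1)$ of forms of degree $d$. If $F$ lifts $\psi$, then for any solution the form $A_0F_1-A_1F_0$ has $2d+1$ zeros and so vanishes. Thus the solutions form a line, and Cramer's rule applies.
\end{proof}

\subsection{Green functions}
We recall some facts from \cite[Chapter 10]{BR} and \cite{Baker09}. Put
\[ u_w=\sum_{n\ge0}d^{-n-1}f_w\circ\varphi^n,\qquad
G_w(x,y)=\lambda_w(x,y)-u_w(x)-u_w(y)+\frac{r_w(\varphi)}{d(d-1)}. \]
The function $G_w$ does not depend on the coordinate on $\bP^1$, and
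\begin{equation}\label{green}
|G_w-\lambda_w|\le2r_w(\varphi),\qquad \sum_wG_w(x,y)=\hh(x)+\hh(y)\quad(x\ne y).
\end{equation}
The functions $f_w,u_w$ extend continuously to the Berkovich line. Let $\zeta$ be the Gauss point, $\mu$ the canonical measure of $\varphi$, and $d\xi$ the length measure. Let $D_\xi$ be the set of points whose path to $\zeta$ passes through $\xi$. Then $\lambda_w(x,y)=\int1_{D_\xi}(x)1_{D_\xi}(y)\,d\xi$. Since $u_w$ is a potential for $\mu$ and $G_w$ is the normalized Arakelov--Green function of $\mu$,
\begin{gather}
u_w(x)-u_w(\zeta)=\int_{[\zeta,x]}\mu(D_\xi)\,d\xi,\label{pot}\\
G_w(x,y)=\int\bigl(1_{D_\xi}(x)-\mu(D_\xi)\bigr)\bigl(1_{D_\xi}(y)-\mu(D_\xi)\bigr)\,d\xi.\label{energy}
\end{gather}

\subsection{The cross ratio and inseparability}
For $x\in\Kbar\setminus\kbar$, let $q(x)$ be the largest $q\in p^{\bZ}$ such that $x^{1/q}$ is separable over $K$. Put $q(x)=\infty$ for $x\in\kbar$. For real $q>0$, the set $\Omega_q=\{x:q(x)\ge q\}$ is a separably closed field. We use three facts.
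\begin{itemize}
\item[(Q1)] An element of degree at most $D$ over $\Omega_q$ lies in $\Omega_{q/D}$.
\item[(Q2)] If $[L:K]\le D$, the positive elements of $w(L^*\cap\Omega_q)$ are at least $q/D$, and $q(x)\le Dh(x)$ for non-constant $x\in L$.
\item[(Q3)] If $\varphi\in\Omega_q(z)$ and $\varphi^r(y)\in\bP^1(\Omega_q)$, then $y\in\bP^1(\Omega_{q/e})$, where $e$ is the ramification index of $\varphi^r$ at $y$. If $y$ is not preperiodic, then $e\ll\di^r$.
\end{itemize}
Facts (Q1) and (Q3) hold because minimal polynomials over $\Omega_q$ have a single root, and because $\varphi$ has index greater than $\di$ at no more than $2d-2$ points. For (Q2), note that $x^{1/q(x)}$ lies in the maximal separable subextension of $L$.

Cross ratios are taken without absolute values. For a finite set $Z\subset\bP^1(\Kbar)$, let $q(Z)$ be the minimum of $q(\chi)$ over the cross ratios $\chi$ of four distinct points of $Z$. Thus $q(Z)=\infty$ exactly when $Z$ is an isotrivial set in the sense of \cite{CHT}.

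An {\bf $\Omega_q$-line} is a set $\sigma^{-1}\bP^1(\Omega_q)$ with $\sigma\in\PGL_2(\Kbar)$. It is {\bf invariant} if $\varphi^\sigma\in\Omega_q(z)$. Three points lie on exactly one $\Omega_q$-line, and $Z$ lies on such a line if and only if $q(Z)\ge q$. To {\bf enlarge} an $\Omega_q$-line is to replace it by the $\Omega_{cq}$-line containing it.

For $L/K$ finite with maximal separable subextension $L_s$, put $\gamma(L)=2+(2g(L_s)-2)/[L_s:K]$. By Riemann--Hurwitz, $\gamma(L)$ increases with $L$, and $\gamma(K)=2g$. Castelnuovo's inequality \cite[Theorem 3.11.3]{St}, applied to $L_s$ and $\kbar(x^{1/q(x)})$, gives
\begin{equation}\label{cast}
\gamma(L(x))\le\gamma(L)+2[L(x):L]_{\rm sep}\,h(x)/q(x).
\end{equation}
Define the truncated counting function
\[ \cN_q(x,y)=\sum_w\min(q,\lambda_w(x,y)). \]
The $abc$ theorem \cite{Mason} says that if $u$ is not a $p$-th power in a function field $F$, then its degree is at most $2g(F)-2+\#u^{-1}\{0,1,\infty\}$. Applying it to $u^{1/q(u)}$, we obtain for non-constant $u\in L$
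\begin{equation}\label{abc}
h(u)\le q(u)\gamma(L)+\sum_{a\in\{0,1,\infty\}}\cN_{q(u)}(u,a).
\end{equation}

\begin{lem}\label{set}
Let $Z\subset\bP^1(L)$ be a finite set of at least four points, and let $x\in\bP^1(L)\setminus Z$. If $q(Z\cup\{x\})\le q<\infty$, then
\[ h(x)\le q\gamma(L)+3\max_{a\in Z}\cN_q(x,a)+O\bigl(\max_{a\in Z}h(a)\bigr). \]
\end{lem}
\begin{proof}
Move three points of $Z$ to $0,1,\infty$. The numbers $x/a$ with $a\in Z\setminus\{0,\infty\}$ are cross ratios involving $x$, and they generate a field containing all the cross ratios. So one of them, say $u$, has $q(u)\le q$. In the original coordinate $u=\sigma(x)$, where $\sigma$ sends three points of $Z$ to $0,1,\infty$. Now use \eqref{abc} and \eqref{lip}.
\end{proof}

\section{A lower bound for canonical heights}\label{heights}

\begin{thm}\label{lang}
There is an integer $N=N(d,g)$ with the following property. Suppose that $O^+_\varphi(\alpha)$ has at least $N$ points, where $\alpha\in\bP^1(K)$. Choose the coordinate so that $\alpha,\varphi(\alpha),\varphi^2(\alpha)$ are $0,1,\infty$. Then $h(\varphi)\ll\hh(\alpha)$. In particular, $\alpha$ is not preperiodic.
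\end{thm}

Put $x_i=\varphi^i(\alpha)$, and let $h_*\ge1$ be the minimum of $h(\varphi^\sigma)$ over $\sigma\in\PGL_2(K)$. In this section a place of $K$ is \emph{good} if some such $\varphi^\sigma$ has good reduction there, and \emph{bad} otherwise. Let $s$ be the number of bad places. By \cite[Theorem 1.9]{Baker09}, $s\ge1$. At a good place, $G_v$ equals $\lambda_v$ in a coordinate with good reduction, so its values are non-negative integers.

Let $X=\{x_1,\dots,x_M\}$ consist of $M\ge6d+6$ distinct points, and let $\nu$ be the uniform probability measure on $X$. We use the following quantities, none of which depends on the coordinate.
\begin{itemize}
\item $\cH$ is the average height of the cross ratio of four distinct points of $X$.
\item $E_v$ is the average of $G_v$ over pairs of distinct points of $X$.
\item $\cD_v$ is the supremum of $\int_\Gamma(\nu-\mu)(D_\xi)^2\,d\xi$ over finite subtrees $\Gamma$ of length at most $1$ in the Berkovich line at $v$.
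\item For an edge $e$ of the Bruhat--Tits tree at any place, $\nu_e$ is the smaller of the $\nu$-masses of its two sides.
\end{itemize}
Recall that the edges at $v$ correspond to the discs $\{x:v(x-a)\ge j\}$ with $a\in K$ and $j\in\bZ$. The vertices correspond to the partitions of $\bP^1(K)$ into residue classes given by the various coordinates.

\begin{lem}\label{twoest}
We have $h_*\ll\cH$ and
\[ \sum_{v\text{ good}}E_v+\sum_{v\text{ bad}}\cD_v\ll\hh(x_M)+h_*\frac{\log M}M. \]
\end{lem}
\begin{proof}
Moving a suitable triple of points of $X$ to $0,1,\infty$, we get $\sum_ih(x_i)\le M\cH$. Then $h(x_i)+h(x_{i+1})\le6\cH$ for at least $2d+1$ indices $i$, and Lemma \ref{interp} gives the first claim.

Now take a coordinate with $h(\varphi)=h_*$. Let $v$ be bad, and put $r=r_v(\varphi)\ge1$. Abbreviate $\nu(D_\xi),\mu(D_\xi)$ to $\nu,\mu$. By \eqref{energy},
\[ E_v=\int\Bigl((\nu-\mu)^2-\frac{\nu(1-\nu)}{M-1}\Bigr)d\xi. \]
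The integrand is at least $-\nu/(M-1)$. It is also at least $-2\nu\mu$, because $M\nu$ is an integer. Using these bounds outside $\Gamma$, we get
\[ E_v\ge\cD_v-\frac1{M-1}-\max_{x\in X}\int_{[\zeta,x]}\min\Bigl(\frac1{M-1},2\mu\Bigr)d\xi. \]
We have $f_v(x)=f_v(y)$ when $\lambda_v(x,y)>r$. So \eqref{lip} shows that $|u_v(x)-u_v(y)|\le rd^{-j}$ when $\lambda_v(x,y)\ge2rj$. By continuity and \eqref{pot}, the integral of $\mu$ over the part of $[\zeta,x]$ beyond distance $2rj$ is at most $rd^{-j}$. Taking $j=\lceil\log_2M\rceil$ gives $E_v\ge\cD_v-O(r\log M/M)$. Finally, $\sum_vE_v\le2\hh(x_M)$ by \eqref{green}.
\end{proof}

\begin{lem}\label{local}
For each integer $A\ge1$ there are $\eta,\eta'>0$ and $M_0$, depending only on $A$ and $d$, with the following property. If $M\ge M_0$ and $v$ is bad, then $\cD_v\ge\eta'$ or $\sum_{\nu_e\ge\eta}\nu_e\ge A$, the sum being over edges at $v$.
\end{lem}
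\begin{proof}
\emph{Step 1.} Let $\epsilon>0$. We find $\rho=\rho(\epsilon,d)>0$ for which the following holds when $M$ is large. Suppose that in some coordinate at least $\epsilon M$ points of $X$ lie in residue classes of mass at most $\rho$. Then $\cD_v$ has a positive lower bound depending only on $\epsilon$ and $d$.

Let $Y$ be the set of indices of these points. Considering the gaps in $Y$, we find $m\le2/\epsilon$ such that $i,i+m\in Y$ for at least $\epsilon^2M/8$ values of $i$. If $\varphi^m$ had constant reduction, it would send all but $d^m$ residue classes into a single class. There would then be at most $(d^m+1)\rho M$ such $i$. So for small $\rho$ the reduction of $\varphi^m$ is non-constant. Its degree is less than $d^m$, since good reduction of an iterate implies good reduction of $\varphi$ \cite[Theorem B]{Ben}. Hence some iterate $\psi$, of degree $D$ bounded in terms of $\epsilon$ and $d$, has non-constant reduction of degree at most $\epsilon D/4$.

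The two reduced forms defining $\psi$ have common zeros $c_i$, with multiplicities $m_i$ satisfying $\sum m_i\ge(1-\epsilon/4)D$. Let $\xi_i$ be the point at distance $1/D$ from $\zeta$ on the edge leading to $c_i$, and let $\Gamma=\bigcup[\zeta,\xi_i]$. This tree has length at most $1$.

Form $f_v$ and $u_v$ for $\psi$, which has the same canonical measure as $\varphi$. Then $u_v(\zeta)=0$, because $\psi$ fixes $\zeta$. Also $u_v(\xi_i)\ge f_v(\xi_i)/D\ge m_i/D^2$. By \eqref{pot}, $\int_\Gamma\mu(D_\xi)\,d\xi\ge(1-\epsilon/4)/D$. On the other hand, the classes $c_i$ have total $\nu$-mass at most $1-\epsilon+D\rho$, which is at most $1-\epsilon/2$ for small $\rho$. So $\int_\Gamma\nu(D_\xi)\,d\xi\le(1-\epsilon/2)/D$. By Cauchy--Schwarz, $\cD_v\ge(\epsilon/4D)^2$.

\emph{Step 2.} Choose a coordinate in which every residue class has mass at most $1/2$; it is found by moving through the tree toward any heavier class. Call the classes of the relation $\lambda_v\ge j$ the balls of level $j$. For $j\ge1$ they are the lighter sides of distinct edges. Put $\eta_0=1$, $\eta_j=\min(\eta_{j-1},\rho(\eta_{j-1}/4A,d))$, and $\eta=\eta_{2A}$.

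Suppose that $\sum_{\nu_e\ge\eta}\nu_e<A$. Then at least half of the points of $X$ lie in balls of level $2A$ of mass less than $\eta$. For each such point take the first $j$ for which its ball of level $j$ has mass less than $\eta_j$. At most $1/\eta_{j-1}$ balls of level $j-1$ have mass at least $\eta_{j-1}$. So for some $j$, one ball of level $j-1$ contains at least $\eta_{j-1}M/4A$ points whose balls of level $j$ have mass less than $\eta_j$. These balls are residue classes at one vertex, and Step 1 applies.
\end{proof}

Fix a separating element $t$ of $K$ and write $x'=dx/dt$. For $n\ge0$, let $\cV_n$ be the space of pairs $(P,Q)$ in $K[z]$ with $\deg P\le n+1$ and $\deg Q\le n-1$. It has dimension $2n+2$. We say that $x\in K$ \emph{solves} $(P,Q)$ if $Q(x)x'=P(x)$. A set $T\subset K$ of $2n+2$ points is \emph{regular} if no nonzero element of $\cV_n$ is solved by all of $T$. The case $n=1$ of the next lemma is the $abc$ theorem for a cross ratio.

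\begin{lem}\label{det}
Let $T$ be a regular set divided into $n+1$ pairs, where $n\ge1$. Let $s_e$ be the number of pairs separated by the edge $e$. Let $\Sigma(T)$ be the number of places at which some cross ratio of $T$ is not a unit. Then, summing over the edges at all places,
\[ \sum_e\lfloor s_e/2\rfloor\le2n\bigl(2g-2+\Sigma(T)\bigr). \]
\end{lem}
\begin{proof}
Let $W\ne0$ be the determinant of $(P,Q)\mapsto(Q(x)x'-P(x))_{x\in T}$ in the monomial basis. Split $T$ as $A\sqcup B$, with $A=\{a_0,\dots,a_n\}$ and $B=\{b_0,\dots,b_n\}$. We claim that
\begin{equation}\label{loewner}
W=\pm\prod_{i,j=0}^n(a_i-b_j)\cdot\det\Bigl(\frac{\chi_{ij}'}{\chi_{ij}}\Bigr)_{1\le i,j\le n},\qquad
\chi_{ij}=\frac{(a_i-b_j)(a_0-b_0)}{(a_i-b_0)(a_0-b_j)}.
\end{equation}
Put $R=\prod_j(z-b_j)$ and $R_j=R/(z-b_j)$. Use the basis consisting of $(R_j,0)$ for $0\le j\le n$, of $(R,0)$, and of $(b_j'R_j-b_0'R_0,R_j-R_0)$ for $1\le j\le n$. The change of basis has determinant $\pm V^2$, where $V$ is the Vandermonde determinant of $B$. On $B$, the first $n+1$ elements give a diagonal matrix of determinant $\pm V^2$, and the others give $0$. At $a_i$, the others give $-R(a_i)$ and $R(a_i)(\ell_{ij}-\ell_{i0})$, where $\ell_{ij}=(a_i'-b_j')/(a_i-b_j)$. Dividing the row of $a_i$ by $R(a_i)$ and subtracting the row of $a_0$ from the rest proves \eqref{loewner}.

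So $\Theta_{A,B}=\det(d\log\chi_{ij})$ is a nonzero $n$-differential. Its poles have order at most $n$ and lie at places counted by $\Sigma(T)$.

Fix $v$. For a disc $D$ with edge $e$, put $\Delta_e=\#(A\cap D)-\#(B\cap D)$. Up to a constant independent of the splitting, the valuation of $\prod(a_i-b_j)$ is the sum of
\[ \#(A\cap D)\,\#(B\cap D)=\bigl(\#(T\cap D)^2-\Delta_e^2\bigr)/4 \]
over all discs below a fixed large radius. Discs are nested or disjoint, so we can order $T$ in such a way that each disc meets it in an interval. Alternating along this order gives a splitting $A^*\sqcup B^*$ with $|\Delta_e|\le1$ for all $e$ at $v$. Since $\pm W$ does not depend on the splitting,
\[ \operatorname{ord}_v\Theta_{A,B}=\operatorname{ord}_v\Theta_{A^*,B^*}+\sum_{e\text{ at }v}\lfloor\Delta_e^2/4\rfloor. \]
Summing over $v$ gives $\sum_e\lfloor\Delta_e^2/4\rfloor\le n(2g-2+\Sigma(T))$.

Now average over the splittings that put one point of each pair in $A$. Then $\Delta_e$ is a sum of $s_e$ independent signs, so $\lfloor\Delta_e^2/4\rfloor$ has mean $\frac12\lfloor s_e/2\rfloor$.
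\end{proof}

\begin{prop}\label{sep}
There is an $M=M(d,g)$ with the following property. If $x_1,\dots,x_N$ are distinct and some cross ratio of $\{x_M,\dots,x_N\}$ is not in $K^p$, then $h_*\ll\hh(x_M)$.
\end{prop}
\begin{proof}
Apply Lemma \ref{local} with $A=129(g+1)$, and put $n=\lceil8/\eta\rceil$. Next choose $\delta>0$ small, and then $M$ large. If $\hh(x_M)/h_*$ is small enough, Lemma \ref{twoest} gives
\begin{equation}\label{small}
\sum_{v\text{ good}}E_v+\sum_{v\text{ bad}}\cD_v\le\delta h_*.
\end{equation}
We derive a contradiction. Take a coordinate in which none of $x_1,\dots,x_N$ is $\infty$.

\emph{Step 1: no nonzero $(P,Q)\in\cV_n$ is solved by more than $3M/5$ points of $X$.} Otherwise $Q\ne0$, and $f=P/Q$ satisfies $x_i'=f(x_i)$ and $x_{i+1}'=f(x_{i+1})$ for at least $M/5-2n-1$ indices $i$. Let $\varphi_z$ be the derivative of $\varphi$ in $z$, and $\varphi_t$ its derivative through the coefficients. For large $M$ we get the identity
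\[ f\circ\varphi=\varphi_zf+\varphi_t. \]
Read this as an identity of rational sections of the pullback of the tangent bundle. There $\varphi_t$ is regular, and $\varphi_z$ is a map of line bundles. So the polar divisor $\Pi$ of the vector field $f\,\partial/\partial z$ satisfies $\varphi^*\Pi\le\Pi$. Hence $\Pi=0$, and $f$ is a polynomial of degree at most $2$.

The identity now propagates $x_i'=f(x_i)$ to all later indices. A cross ratio of four solutions of a Riccati equation has derivative $0$. This contradicts the hypothesis.

\emph{Step 2: a random regular set.} We choose $n+1$ pairs from $X$ in turn, keeping their union $T$ regular. Suppose $j$ pairs have been chosen. We partition $X\setminus T$ into classes so that two points from different classes extend $T$ to a regular set. For $j=0$, use singletons.

For $j\ge1$, the elements of $\cV_j$ solved by $T$ form a plane complementary to $\cV_{j-1}$. If $(P_1,Q_1),(P_2,Q_2)$ is a basis of it, then $P_1Q_2-P_2Q_1$ has degree exactly $2j$ and vanishes on $T$. So it has no other zeros, and each $x\notin T$ solves exactly one line in this plane. These lines define the classes.

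By Step 1, we can group the classes into two parts, each with at least a third of the points of $X\setminus T$. Choose one point uniformly and independently from each part. This process has two properties.

First, any two of the chosen points take prescribed values with probability at most $16/M^2$. A good place is counted by $\Sigma(T)$ only if $G_v\ge1$ on two points of $T$. So by \eqref{small}, the expected value of $\Sigma(T)$ is at most $s+O(n^2\delta h_*)$.

Second, suppose that an edge has at least $m$ unused points on each side. Then it separates the next pair with probability at least $m/2M$. Indeed, let $a,b$ be the proportions of the two parts lying on one side. The probability is $a(1-b)+b(1-a)$, which is at least $|a-b|$ and at least $\min(a,1-a)$. The proportion of all unused points on that side lies between $a$ and $b$, and the claim follows.

\emph{Step 3: conclusion.} Put $m_e=M\nu_e$. The edge $e$ separates both of the first two pairs with probability at least $m_e(m_e-1)/4M^2$. The height of a cross ratio of $a,b,a',b'$ is the number of edges separating $\{a,b\}$ from $\{a',b'\}$. So $\cH\ll\sum_em_e(m_e-1)/M^2$. Lemmas \ref{twoest} and \ref{det}, applied to the first two pairs, give $h_*\ll g+s+\delta h_*$. For small $\delta$ this yields $h_*\ll s$.

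We may therefore take $\delta$ so small that the expected value of $\Sigma(T)$ is at most $2s$, and that at most $s/2$ bad places have $\cD_v\ge\eta'$. If $\nu_e\ge\eta$, each pair is separated by $e$ with probability at least $\nu_e/4$. So $\lfloor s_e/2\rfloor$ has expectation at least $(n\nu_e/4-1)/2\ge n\nu_e/16$. Lemmas \ref{local} and \ref{det} now give
\[ \frac{As}2\le\sum_{\nu_e\ge\eta}\nu_e\le32(2g+2s)\le64(g+1)s, \]
contrary to the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lang}]
It suffices to show that $h_*\ll\hh(x_N)$ for a suitable bounded $N$. Indeed, in a coordinate realizing $h_*$, the points $x_0,x_1,x_2$ then have height $\ll\hh(\alpha)$. We may assume that $\hh(x_N)\le h_*$.

Put $N'=N-2d-1$, and $q_i=q(\{x_i,\dots,x_N\})$ for $1\le i\le N'$. Move the last three points to $0,1,\infty$. In this coordinate $h(\varphi)\ll h_*$, and $\varphi$ is defined over $K^{q_{N'}}$ by Lemma \ref{interp}. Hence $q_{N'}s\ll h_*$ and $q_i=\min(q_{N'},q(x_i))$.

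Let $M$ be as in Proposition \ref{sep}. Suppose that $q_i=q_{i+M-1}$ for some $i$. Apply that proposition to $x_i,\dots,x_N$ over the field $K^{q_i}$, which has genus $g$. Passing back to $K$ multiplies all heights by $q_i$, and we are done.

Otherwise $q_{i+M}\ge2q_i$ whenever $i+M\le N'$. Take $X=\{x_1,\dots,x_{N'}\}$ and an integer $J\ge1$. For all but a proportion $O(JM/N')$ of the quadruples in $X$, the two smallest indices $i<j$ differ by at least $JM$. The cross ratio $\chi$ is then the image of $x_i$ under an element of $\PGL_2(K^{q_j})$, so $q(\chi)=q_i\le2^{-J}q_{N'}$. By \eqref{abc},
\[ h(\chi)\le2^{-J}q_{N'}(2g+s)+\sum_{v\text{ good}}\sum_{x\ne y}G_v(x,y), \]
where $x,y$ run over the quadruple. The remaining quadruples have $h(\chi)\ll h_*$. Averaging and using Lemma \ref{twoest}, we find
\[ h_*\ll\Bigl(2^{-J}+\frac{JM+\log N'}{N'}\Bigr)h_*+\hh(x_N). \]
Now choose $J$ large, and then $N$ large.
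\end{proof}

\section{Inseparability of inverse images}\label{inverse}

From now on $m=2d+3$.

\begin{lem}\label{pre}
We have $\ds\ge2$. There is at most one exceptional point, and there is a non-exceptional fixed point. If $b$ is not exceptional, then $\#\varphi^{-3}(b)\ge2$ and $\#\varphi^{-j}(b)\ge j-2$ for all $j$.
\end{lem}
\begin{proof}
Purely inseparable maps and the maps $az^{\pm d}$ are isotrivial. This gives the first two claims. If there is an exceptional point, then $\varphi$ is conjugate to a polynomial, which has a finite fixed point.

By Riemann--Hurwitz, the set $\cT$ of points with only one preimage has at most two elements. Put $Z_j=\varphi^{-j}(b)$. Then $\#Z_{j+1}>\#Z_j$ unless $Z_j\subset\cT$. If $\#Z_3=1$, two of $Z_0,Z_1,Z_2$ coincide, and $b$ is exceptional. If $\#Z_5=2$, then $Z_3=Z_4=\cT$, and again $b$ is exceptional. So $\#Z_5\ge3$, and from then on the sizes increase strictly.
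\end{proof}

\begin{lem}\label{qbound}
If there is an invariant $\Omega_q$-line, then $q\ll h(\varphi)$.
\end{lem}
\begin{proof}
Let $b$ be a non-exceptional fixed point. By (Q1), the set $Z=\varphi^{-m}(b)$ lies on the enlarged line. It has at least $2d+1$ points and $\varphi(Z)\subset Z$. So by Lemma \ref{interp} it has a non-constant cross ratio. This cross ratio has bounded degree and height $\ll h(\varphi)$, and (Q2) applies.
\end{proof}

The next result is a quantitative counterpart of \cite[Theorem 3.1]{CHT}.

\begin{prop}\label{rigid}
Suppose that $\varphi$ is not additive and $b$ is not exceptional. For $m\le j\le m+7$, let $\Lambda_j$ be an $\Omega_q$-line containing $\varphi^{-j}(b)$. Then $\Lambda_{m+7}$ becomes invariant after enlargement.
\end{prop}
\begin{proof}
Write $\Lambda_j=\sigma_j^{-1}\bP^1(\Omega_q)$. By Lemmas \ref{interp} and \ref{pre}, the maps $\varphi_j=\sigma_{j-1}\varphi\sigma_j^{-1}$ lie in $\Omega_q(z)$. We show that, after enlarging all the lines, $\Lambda_{m+1}\cap\Lambda_{m+2}$ contains a non-exceptional point $a$.

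Call a point with fewer than $\ds$ preimages a branch point. There is at least one. The branch points of $\varphi_j$ have bounded degree over $\Omega_q$. So by (Q1), after enlargement every branch point of $\varphi$ lies on $\Lambda_m,\dots,\Lambda_{m+6}$. If one of them is not exceptional, take it as $a$.

Otherwise we may assume that $\varphi$ is a polynomial with branch point $\infty$, and that $\sigma_m,\sigma_{m+1},\sigma_{m+2}$ are affine. Write $\varphi(z+y)=\sum_i\varphi^{[i]}(z)y^i$. If $\varphi^{[i]}$ were constant for all $i\ge1$, then $\varphi-\varphi(0)$ would be an additive polynomial. Moving a finite fixed point to $0$ would then show that $\varphi$ is additive. So some $\varphi^{[i]}$ with $i\ge1$ is non-constant, and we let $a$ be a root of it. For $j=m+1,m+2$, the point $\sigma_j(a)$ is a root of $\varphi_j^{[i]}$, and (Q1) applies again.

After one more enlargement, $\varphi^{-5}(a)$ lies on both $\Lambda_{m+6}$ and $\Lambda_{m+7}$. It has at least three points, so these lines coincide. Since $\varphi_{m+7}$ is defined over $\Omega_q$, this line is invariant.
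\end{proof}

For the rest of this section $\phi=\sum c_iz^{p^i}$ is monic and non-isotrivial of degree $d$, so $p\le d$. Let $V_\ell$ be the set of roots of $\phi^\ell$. It is an $\Fp$-vector space with $\ds^\ell$ elements.

\begin{lem}\label{addline}
If an $\Omega_q$-line $\Lambda$ contains $a+V_m$, then $\phi\in\Omega_{cq}[z]$ and $\Lambda-a\subset\bP^1(\Omega_{cq})$.
\end{lem}
\begin{proof}
The line $\Lambda-a$ is invariant for $\phi$ by Lemma \ref{interp}. After enlargement it contains the fixed points $0$ and $\infty$, so it equals $u\,\Omega_{cq}\cup\{\infty\}$ for some $u$. Then $\phi(uz)/u\in\Omega_{cq}[z]$. Its leading coefficient is $u^{d-1}$, and $p\nmid d-1$. Hence $u\in\Omega_{cq}$.
\end{proof}

\begin{lem}\label{ore}
Let $J\ge1$, $\ell=2J$, and $P=\ds^\ell/p^J$. Let $Q\ge p^J$ be a power of $p$, and let $\pi:V_\ell\to V_\ell$ be $\Fp$-linear. There are polynomials $W_1,W_2$ in $Y,Y'$ such that
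\[ W_1(\delta^Q,\delta)=W_2(\delta^Q,\delta)=\pi(\delta)\qquad(\delta\in V_\ell), \]
and such that $W_1-Y^P$ and $W_2-Y'^P$ are linear combinations of the $Y^{p^i},Y'^{p^i}$ with $p^i<P$. Their coefficients lie in $\Fp(V_\ell)$ and have joint height $h(W)\le C^JQh(\phi)$. For all $y,y'\in\Kbar$,
\begin{equation}\label{Wheight}
\tfrac12P\,h(1:y:y')-h(W)\le h\bigl(1:W_1(y,y'):W_2(y,y')\bigr)\le P\,h(1:y:y')+h(W).
\end{equation}
\end{lem}
\begin{proof}
Some $c_i$ has a pole $w$, so $\phi$ has a root $\delta_1$ with $w(\delta_1)<0$. Let $\delta_{j+1}$ be a root of $\phi(z)=\delta_j$ of largest valuation. By the Newton polygon, $w(\delta_j)=f(w(\delta_{j+1}))$, where $f(x)=\min_i(w(c_i)+p^ix)$. The function $f$ is increasing, and $f(x)<x$ for $x<0$. Hence $w(\delta_1)<w(\delta_2)<\cdots$, and the nonzero elements of $V_\ell$ have at least $2J$ distinct valuations. The nonzero roots of a nonzero polynomial with at most $2J$ terms have fewer than $2J$ distinct valuations. So the functions $\delta^{p^i},\delta^{Qp^i}$ with $0\le i<J$ are linearly independent on $V_\ell$.

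Let $U_j$ be the $\Kbar$-span of the $\delta^{p^i},\delta^{Qp^i}$ with $0\le i<j$ in $\operatorname{Hom}_{\Fp}(V_\ell,\Kbar)$. The latter space has dimension $D\ge2J$, where $p^D=\ds^\ell$, and it is spanned by the $\delta^{p^i}$. If $U_{j+1}=U_j$, then $U_j$ is closed under $p$-th powers, so it is the whole space. Since $\dim U_J=2J$, it follows that $U_{D-J}$ is the whole space. This gives $W_1$ and $W_2$. Cramer's rule, applied on a basis of $V_\ell$, gives the claims about the coefficients.

The upper bound in \eqref{Wheight} is clear. For the lower bound, at each place use the leading term in whichever of $y,y'$ is larger, and note that all other terms have degree at most $P/2$.
\end{proof}

\section{Truncated counting functions along orbits}\label{counting}

Let $\varphi,\alpha,\beta$ be defined over $K_0$, with $\alpha$ not preperiodic and $\beta$ not exceptional. Put
\[ x_n=\varphi^n(\alpha),\qquad h_n=\hh(x_n)=d^nh_0,\qquad H=\hh(\alpha)+\hh(\beta). \]
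We use the \emph{normalized coordinate}, in which $x_0,x_1,x_2$ are $0,1,\infty$. By Theorem \ref{lang}, $1\le h(\varphi)\ll h_0$, and so $|h-\hh|\ll h_0$.

Let $b$ be a non-exceptional point with $\hh(b)\le H$ and $b\ne x_n$. Let $m\le j\le m+7$ and $n\ge j$, and suppose that $\varphi^{-j}(b)\subset\bP^1(L)$. Lemma \ref{set} and \eqref{lip} show that
\begin{equation}\label{star}
h_n\ll q\gamma(L)+\cN_q(x_n,b)+H\qquad\text{if }q\bigl(\varphi^{-j}(b)\cup\{x_{n-j}\}\bigr)\le q<\infty.
\end{equation}
Our task is to remove the term $q\gamma(L)$.

\begin{prop}\label{nonadd}
Let $b$ be a non-exceptional point of degree at most $d^3$ over $K$, with $\hh(b)\le H$. Suppose that $\varphi$ is not additive, or that the forward orbit of $b$ has bounded size. If $h_n\ge CH$, then there is a $q\ll h_0$ such that
\[ h_n\ll\cN_q(x_n,b). \]
Moreover, $b$ and $x_n$ lie on an invariant line $\sigma^{-1}\bP^1(\Omega_q)$, where $\sigma$ is defined over an extension of bounded degree and $h(\sigma)\ll H$.
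\end{prop}
\begin{proof}
Put $Z_j=\varphi^{-j}(b)$ and $L=K(Z_{m+7})$. Let $q'$ be the minimum of $q(Z_j\cup\{x_{n-j}\})$ over $m\le j\le m+7$. For any finite $q\le q'$, the $\Omega_q$-line through $Z_{m+7}$ becomes invariant after enlargement. If $\varphi$ is not additive, this is Proposition \ref{rigid}. Otherwise use a coordinate in which $\varphi$ is a monic additive polynomial, and apply Lemma \ref{addline} with $a\in Z_{m+7}$. The orbit of $a$ has bounded size, so $a\in\Omega_{cq}$ by (Q1), and the enlarged line is $\bP^1(\Omega_{cq})$.

By Lemma \ref{qbound}, $q'\ll h_0$. We obtain an invariant $\Omega_q$-line with $q=cq'$ that contains $Z_{m+7}$, $b$, and $x_n$. Let $\sigma$ send three points of $Z_{m+7}$ to $0,1,\infty$.

Let $2\le J\le n$. The field $L$ is generated over $K$ by $\sigma(Z_{m+7})$ and the three points $\sigma x_{n-J}$, $\sigma x_{n-J+1}$, $\sigma x_{n-J+2}$, because these three values determine $\sigma$. By (Q3), all these generators lie in $\bP^1(\Omega_{cq/\di^J})$. Their heights are $\ll h_{n-J}+H$. Since $\di\le d/2$, inequality \eqref{cast} gives
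\[ q\gamma(L)\ll q+\di^J(h_{n-J}+H)\ll2^{-J}h_n+d^JH. \]
Insert this into \eqref{star}, and choose first $J$ and then $C$ large.
\end{proof}

Now suppose that $\varphi$ is additive. Its exceptional point $\omega$ is unique, hence fixed by $\Aut(\Kbar/K_0)$, and $h(\omega)\ll h_0$. Move $\omega$ to $\infty$ by a map $\sigma_0$ of height $\ll h_0$ defined over $K_0(\omega)$. Let $\kappa^{d-1}$ be the leading coefficient of $\varphi^{\sigma_0}$, and put
\[ z_n=\kappa(\sigma_0x_n-\sigma_0\beta). \]
Then $z_{n+1}=\psi(z_n)$, where $\psi=\phi+\psi(0)$ and $\phi$ is a monic, non-isotrivial additive polynomial with $h(\phi)\ll h_0$. The change of coordinate has height $\ll H$ and sends $\beta$ to $0$. Let $q_\phi$ be the minimum of $q(c_i)$ over the coefficients of $\phi$. By (Q2), $q_\phi\ll h_0$.

We will use the following construction twice. Take $J,\ell,Q,\pi$ as in Lemma \ref{ore}, and indices $n<n'$ with $Q\asymp d^{n'-n}$ and $h_n\ge C^JH$. For a root $a$ of $\psi^\ell$, put
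\begin{equation}\label{theta}
y=z_{n-\ell}-a,\qquad y'=z_{n'-\ell}-a,\qquad\theta_i=W_i(y^Q,y')\quad(i=1,2).
\end{equation}
Then $\phi^\ell(y)=z_n$, so $h(y)=d^{-\ell}h_n+O(H)$, and similarly for $y'$. For large $C$, \eqref{Wheight} gives
\begin{equation}\label{thetaht}
h(1:\theta_1:\theta_2)\asymp p^{-J}\di^{-\ell}h_{n'},
\end{equation}
and $h(W)$ and $h_0$ are as small a fraction of the right side as we wish. The same estimate holds if $y$ and $y'$ are multiplied by a nonzero constant.

\begin{prop}\label{add}
If $\varphi$ is additive, then $h_n\ll\cN_{q_\phi}(x_n,\beta)$ for all but a bounded number of the $n$ with $h_n\ge H$.
\end{prop}
\begin{proof}
Let $a_0$ be a root of $\psi^m$, and put $L=K(\omega,\kappa,V_m,a_0)$ and $q_n=\min(q_\phi,q(z_n))$. The field $L$ is generated over $K(\omega)$ by $V_m$, $z_n$, and $z_{n-m}-a_0$. These lie in $\Omega_{cq_n}$, since $\phi^m(z_{n-m}-a_0)=z_n$. So \eqref{cast} gives $q_n\gamma(L)\ll h_n$ whenever $n\ge m$ and $h_n\ge H$.

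By Lemma \ref{addline}, if $a_0+V_m$ and $z_{n-m}$ lie on an $\Omega_q$-line, then $q\ll q_n$. Thus \eqref{star} gives
\[ h_n\ll q_n\gamma(L)+\cN_{q_\phi}(x_n,\beta)+H. \]
So if $h_n\ge CH$, either the conclusion holds or $q_n\gamma(L)\asymp h_n$. We show that the latter cannot hold for two indices $n<n'$ with $h_n/H$ and $n'-n$ both large.

Suppose it does. Then $\gamma(L)>0$, and $Q=q_{n'}/q_n\asymp d^{n'-n}$ is a power of $p$. Fix a large $J\ge m$. Use \eqref{theta} with $\pi=\phi^{\ell-m}$, choosing $a$ with $\psi^{\ell-m}(a)=a_0$. By (Q3), the elements $y^Q,y'$ and the set $V_\ell$ lie in $\Omega_{q_{n'}/\di^\ell}$. Hence so do the $\theta_i$, and \eqref{thetaht} gives
\begin{equation}\label{thetasmall}
h(\theta_i)/q(\theta_i)\ll p^{-J}h_{n'}/q_{n'}\ll p^{-J}\gamma(L).
\end{equation}
Let $F$ be generated over $K(\omega)$ by $V_\ell$ and the coefficients of $\phi$. By \eqref{cast}, with constants that now also depend on $J$,
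\begin{equation}\label{Fsmall}
\gamma(F)\ll_Jh_0/q_\phi\ll_J\gamma(L)h_0/h_n.
\end{equation}

An automorphism $\tau\in\Aut(\Kbar/F)$ multiplies $\kappa$ and every $z_i$ by a root of unity $\rho$. As it fixes $\phi$, we have $\phi(\rho z)=\rho\phi(z)$. Hence $\tau y=\rho y+\delta$ and $\tau y'=\rho y'+\delta$ for one and the same $\delta\in V_\ell$. Since $\phi^{\ell-m}(y)=z_{n-m}-a_0$, the automorphism $\tau$ fixes $L$ if and only if $\rho=1$ and $\pi(\delta)=0$. On the other hand,
\[ \tau\theta_i-\theta_i=W_i\bigl((\rho-1)^Qy^Q,(\rho-1)y'\bigr)+\pi(\delta). \]
If $\rho\ne1$, these two differences cannot both vanish, by \eqref{thetaht} and the bound $h(\pi(\delta))\ll h_0$. If $\rho=1$, they equal $\pi(\delta)$.

So $F(\theta_1,\theta_2)$ and $FL$ are fixed by the same automorphisms. They therefore have the same maximal separable subextension, and their separable degree over $F$ is bounded independently of $J$. By \eqref{cast} and \eqref{thetasmall},
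\[ \gamma(L)\le\gamma(FL)\le\gamma(F)+Cp^{-J}\gamma(L). \]
This contradicts \eqref{Fsmall} if $J$ is large and then $h_n/H$ is large.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

If $\alpha$ is preperiodic, its orbit has bounded size by Theorem \ref{lang}. So assume that it is not, and use the notation of Section \ref{counting}. Let $I$ be the set of $n\ge1$ for which $x_n$ is $S$-integral relative to $\beta$ in the original coordinate.

At $v\notin S$, minimality says that the original resultant has valuation at most $r_v(\varphi)$, where $\varphi$ is now written in the normalized coordinate. Since $G_v$ does not depend on the coordinate, \eqref{green} gives $\lambda_v(x_n,\beta)\le4r_v(\varphi)$ for $n\in I$. Thus
\begin{equation}\label{quasi}
\sum_{w\text{ not above }S}\lambda_w(x_n,\beta)\ll h_0,\qquad\cN_q(x_n,\beta)\ll q\deg S+h_0\qquad(n\in I).
\end{equation}
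This is the only use of minimality in this section. Put $B=1+\deg S$. By Propositions \ref{nonadd} and \ref{add} and by \eqref{quasi}, all but a bounded number of $n\in I$ satisfy
\begin{equation}\label{high}
h_n\ll H+Bh_0.
\end{equation}

It remains to bound $H$, which we do by treating $\beta$ as the unknown. Let $n_1<n_2<n_3$ be the first three elements of $I$, and let $n_4$ be the first element that is at least $n_3+C$. If these do not exist, then $\#I$ is bounded. Put $Z=\{x_{n_1},\dots,x_{n_4}\}$. Its cross ratio $\chi$ has height $h_{n_4}+O(h_{n_3})$, so it is non-constant for large $C$. Hence
\[ q(Z\cup\{\beta\})\le q(\chi)\le h(\chi)\ll h_{n_4}. \]
Lemma \ref{set} with $x=\beta$ and $L=K$, together with \eqref{quasi}, gives $H\ll Bh_{n_4}$.

By \eqref{high}, all but a bounded number of $n\in I$ now satisfy $n\le n_4+\log_dB+O(1)$. Only a bounded number of elements of $I$ are less than $n_4$. Therefore $\#I\le\log_dB+O(1)$. \qed

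\section{Proof of Theorems \ref{card} and \ref{zsig}}\label{proofcard}

We keep the notation above. The following count of primes shared by two iterates is modelled on \cite{GNT}. The difference is that it must keep track of inseparability.

\begin{prop}\label{prim}
Suppose that $\varphi$ is not additive or that $\beta$ is periodic. Let $\cM\subset\{1,\dots,n-1\}$, with $x_i\ne\beta$ for $i\in\cM$, and assume that
\[ h_n\ge CH\Bigl(1+\sum_{i\in\cM,\ h_i<H}\di^{\,n-i}\Bigr). \]
Then there are at least $cd^n$ places $v$ of $K$, of good reduction in the normalized coordinate, such that $\lambda_v(x_n,\beta)>0$ and $\lambda_v(x_i,\beta)=0$ for all $i\in\cM$.
\end{prop}
\begin{proof}
If $\beta$ is not periodic, put $b=\beta$ and $j=0$. Otherwise Lemma \ref{pre} gives a non-periodic $b\in\varphi^{-3}(\beta)$, and we let $j$ be minimal with $\varphi^j(b)=\beta$. In this case the orbit of $b$ has bounded size by Theorem \ref{lang}.

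Apply Proposition \ref{nonadd} to $b$ and $x_{n-j}$, obtaining $q$ and $\sigma$. The places with $\lambda_w(x_{n-j},b)>0$ have measure $\gg h_n/q$.

By (Q3), $\sigma x_{n-r}\in\bP^1(\Omega_{cq/\di^r})$ for $0\le r\le n$. Since $x_0,x_1,x_2$ are $0,1,\infty$, both $\sigma$ and $\varphi$ are defined over $\Omega_{cq/\di^n}$. By (Q2), the places where $\varphi$ or $\varphi^\sigma$ has bad reduction have measure $\ll(2^{-n}h_n+H)/q$, and we discard them. At the remaining places $\lambda_w(x,y)=G_w(x,y)=\lambda_w(\sigma x,\sigma y)$. Write $x\equiv y$ if this number is positive.

Let $i=n-r\in\cM$. We bound in two ways the measure of the places where $x_{n-j}\equiv b$ and $x_i\equiv\beta$. The congruence $x_i\equiv\beta$, together with \eqref{basic} and (Q2), gives the bound
\[ O\bigl(\di^r(h_i+H)/q\bigr). \]
Also $\varphi^{r-j}(\beta)\equiv b$ if $r\ge j$, and $\varphi^{j-r}(b)\equiv\beta$ if $r<j$. In each case the two points are distinct and lie on the invariant line. This gives the bound $O(d^rH/q)$.

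Use the second bound for $r\le r_0$ and the first for $r>r_0$. Since $\di^rh_i\le2^{-r}h_n$, the total is
\[ \ll\frac1q\Bigl(d^{r_0}H+2^{-r_0}h_n+H\sum_{i\in\cM,\ h_i<H}\di^{\,n-i}\Bigr). \]
Choose first $r_0$ and then $C$ large. A set of measure $\gg h_n/q\gg d^n$ remains, and on it $x_n\equiv\beta$.
\end{proof}

Suppose that a place given by Proposition \ref{prim} does not lie above $S$. By minimality the original map also has good reduction there. So its values of $\lambda_v$ are the same in both coordinates. In particular, if $n\in I$, then all these places lie above $S$.

\begin{proof}[Proof of Theorem \ref{zsig}]
Take $\cM=\{1,\dots,n-1\}$. We have $1+\sum_i\di^{\,n-i}\le n2^{-n}d^n$. So Proposition \ref{prim} applies once $2^n/n\ge CH/h_0$. It gives a place outside $S$ once $cd^n>\deg S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{card}]
We may again assume that $\alpha$ is not preperiodic. Put $s=\#S$. The numbers $\lambda_w(x_n,\beta)$ and, in the additive case, $w(z_n)$ depend only on the place of $K_0$ below $w$. Fix a large constant $C_1$. Call $n\in I$ \emph{low} if $h_n\le H/C_1$, and \emph{high} if $h_n\ge C_1H$. A bounded number of indices are neither.

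\emph{Low indices.} If there are any, then $h(\beta)\ge H/2$. For each $v\in S$, mark a low index $i$ that maximizes $\lambda_v(x_i,\beta)$, provided that the maximum is positive. If $n$ is low and unmarked, then $\lambda_v(x_n,\beta)\le\lambda_v(x_n,x_i)$. By \eqref{basic} and \eqref{quasi},
\[ H\ll h_0+\sum_{i\text{ marked}}(h_n+h_i)\ll sh_n+H/C_1. \]
So $sh_n\gg H$. Thus at most $s$ low indices are marked, and $O(\log(s+2))$ are unmarked.

\emph{High indices, when $\varphi$ is not additive or $\beta$ is periodic.} Apply Proposition \ref{prim} to each high $n$, with $\cM$ the set of smaller high indices. This assigns distinct places of $S$ to the high indices, so there are at most $s$ of them.

\emph{High indices, when $\varphi$ is additive and $\beta$ is not periodic.} Let $J$ be minimal with $p^J\ge C_2(s+1)$, where $C_2$ is a large constant, and put $\ell=2J$. After discarding $O(\log(s+2))$ indices, we are left with a set $I'$ on which $h_n\ge C^JH$ and the conclusion of Proposition \ref{add} holds.

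Call $w$ \emph{ordinary} if the coefficients of $\phi$ are integral at $w$ and the lowest nonzero one is a unit. By (Q2), the other places have measure $\ll h_0/q_\phi$. So by \eqref{quasi} and \eqref{lip},
\begin{equation}\label{mass}
\sum_{w\text{ ordinary, above }S}\frac{w^+(z_n)}{h_n}\gg1\qquad(n\in I').
\end{equation}
Let $t_w$ be the least $t\ge0$ with $w(z_t)>0$, or $\infty$ if there is none. We claim that for $n<n'$ in $I'$,
\begin{equation}\label{overlap}
\sum_w\min\Bigl(\frac{w^+(z_n)}{h_n},\frac{w^+(z_{n'})}{h_{n'}}\Bigr)\ll p^{-J}.
\end{equation}
Here the sum is over all ordinary $w$ if $r=n'-n<\ell$, and over the ordinary $w$ with $t_w+\ell\le n$ if $r\ge\ell$.

If $r<\ell$, use $z_{n'}-\phi^r(z_n)=\psi^r(0)$. This element is nonzero because $\beta$ is not periodic. So the sum is at most $h(\psi^r(0))/h_n\ll d^\ell H/h_n$, as required.

If $r\ge\ell$, use \eqref{theta} with $Q=d^r$ and $\pi=0$. The $\theta_i$ then do not depend on the root $a$, and by \eqref{thetaht} one of them is nonzero. Let $w$ contribute to the sum, put $t=t_w$, and write $x\equiv x'$ for $w(x-x')>0$. The map $\psi$ preserves this relation. From $z_t\equiv0\equiv z_n$ we get $z_{t+r}\equiv z_{n'}\equiv z_t$, and hence $z_{n'-\ell}\equiv z_{n-\ell}$. As $\psi^\ell$ is monic, we can choose $a\equiv z_{n-\ell}$. Since $w$ is ordinary, $w(y)=\di^{-\ell}w(z_n)$ and $w(y')=\di^{-\ell}w(z_{n'})$. For the nonzero $\theta_i$ it follows that
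\[ \di^{-\ell}\sum_w\min\bigl(Qw^+(z_n),w^+(z_{n'})\bigr)\le h(\theta_i)+h(W)\ll p^{-J}\di^{-\ell}h_{n'}. \]
This is \eqref{overlap}.

For each $v\in S$, mark at most two elements of $I'$. The first maximizes $w^+(z_n)/h_n$ among the $n$ with $t_w\le n<t_w+\ell$. The second maximizes it among the $n\ge t_w+\ell$. If some $n\in I'$ were unmarked, then \eqref{overlap} would bound the sum in \eqref{mass} by $O(sp^{-J})$. This is impossible for large $C_2$. Hence $\#I'\le2s$.

In all cases $\#I\le3s+O(\log(s+2))\le4s+O(1)$.

Finally, let $\varphi$ be separable and not additive. Since $\di=1$ and $\#I\ll s+1$, Proposition \ref{prim} applies with $\cM=\{i\in I:i<n\}$ whenever $n\in I$ and $h_n\ge C(s+1)H$. The places of $S$ assigned to these $n$ are distinct from one another and from the places that mark a low index. Only $O(\log(s+2))$ other indices remain.
\end{proof}

\section{Examples}\label{examples}

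\begin{ex}\label{ex1}
Fix $\varphi$, $\beta$, and a point $\alpha$ that is not preperiodic. Let $S_n$ consist of the places of bad reduction and the places where $\lambda_v(x_i,\beta)>0$ for some $i\le n$ with $x_i\ne\beta$. By \eqref{basic}, $\deg S_n$ is at most a constant times $d^n$, where the constant depends on $\varphi,\alpha,\beta$. At least $n-1$ points of the orbit are $S_n$-integral relative to $\beta$. So Theorem \ref{main} is sharp up to the additive constant.
\end{ex}

\begin{ex}\label{ex2}
Let $\varphi=z^2+t$ and $\alpha=0$, and fix $n$. For a large enough finite field $k$ of odd order, the prime tuple theorem of Bary-Soroker \cite{BS} gives $\beta\in k[t]$ such that the polynomials $\beta-\varphi^i(0)$ with $1\le i\le n$ are all irreducible. Let $S$ consist of these primes and $\infty$. Then at least $\#S-1$ points of the orbit are $S$-integral relative to $\beta$.
\end{ex}

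\begin{ex}\label{ex3}
For the isotrivial map $\varphi=z^p+z$ and $n$ a power of $p$, we have $\varphi^n(t)-t=t^{p^n}$. So the orbit of $t$ has infinitely many points that are $\{0,\infty\}$-integral relative to the non-exceptional point $t$.
\end{ex}

\begin{ex}\label{ex4}
Let $d=p^2$, $\varphi=z^d+uz^p+z$, and $n\ge2$. Division in the ring of additive polynomials over the perfect ring $\Fp[u^{1/p^\infty}]$ gives
\[ z^{d^{2n}}=\varphi^n(A(z))-B(z), \]
with $A$ monic of degree $d^n$ and $\deg B<d^n$. Here $B\ne0$, since $\varphi^n\circ A$ has nonzero roots. Put $u=t^q$, where $q$ is a power of $p$ so large that all coefficients lie in $\Fp[t]$. Then $\varphi$ is non-isotrivial and has good reduction away from $\infty$.

For large $e$, take $\alpha=A(t^e)$ and $\beta=B(t^e)$. Then $\hh(\beta)<\hh(\alpha)$ and $\varphi^n(\alpha)-\beta$ is a power of $t$, while $t$ also divides $\varphi(\alpha)-\beta$. Since $n$ is arbitrary, Theorem \ref{zsig} fails for additive maps, and the exceptions in Proposition \ref{add} can occur arbitrarily late in an orbit.
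\end{ex}

\end{document}
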